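# Quantized Kronecker flows and the Berry–Tabor conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spectrum of an infinite dimensional quantized Kronecker flow on the scale of the mean level spacing. Under a doubling condition on the frequencies, and with no arithmetic hypothesis, we prove that the levels never repel. Under the same condition we prove that Poissonian pair correlation implies convergence of the unfolded spectrum to a Poisson process. We then prove the Berry–Tabor conjecture for the flow with frequencies $1,\lambda,\lambda^2,\ldots$, for almost every $\lambda>1$. In particular, its level spacings are exponentially distributed.

## I. Introduction

This paper is concerned with the fine structure of the spectrum of quantized Kronecker flows. Such a flow is the free Bose field built on an infinite sequence of frequencies $\omega_k$. Its energy levels are the sums $\sum n_k\omega_k$ with nonnegative integer coefficients. Klimek and Leśniewski [KL] found the asymptotic number of levels, and used it to construct the classical limit and to prove quantum ergodicity. The next basic question of quantum chaos is how the levels are spaced. The Berry–Tabor conjecture [BT] predicts that the levels of a generic integrable system look locally like a Poisson process.

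With finitely many frequencies the prediction fails. Harmonic oscillators are the exception noted in [BT], and two generic oscillators have no limiting spacing law at all [B]. Marklof [Mar] obtained limit laws for linear forms by averaging over all the coefficients, and showed that these laws approach the Poissonian ones as the number of variables grows.

We prove three results for a fixed Hamiltonian with infinitely many frequencies. First, the levels never repel: each factorial moment of the number of levels in a window is asymptotically at least its Poisson value. Second, if the pair correlation is Poissonian, then so is the whole local point process. These two statements are deterministic. They require only a doubling condition, which holds for the Klein–Gordon frequencies of [KL] at every mass. Third, for almost every $\lambda>1$ the system $\omega_k=\lambda^k$ has Poissonian pair correlation, and hence exponentially distributed spacings, along the full sequence of energies.

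The rigorous work on the conjecture known to us is of two kinds. For families with finitely many parameters it concerns correlations of bounded order: pair correlation in [Sa], [EMM], [KMW], [L], and correlations of order $k$ for tori of dimension at least $2k$ in [V]. Such results do not determine the spacing law. For example, $\sqrt n$ mod 1, with the squares removed, has Poissonian pair correlation but non-exponential gaps [EMV], [EM]. Full Poisson laws have been proved when the number of random parameters is unbounded, as for random curves [Si], [Maj] and spin systems with independent random fields [BCMN], [DH]. For free fermions the Poisson law was observed numerically in [CMM]. Benjamini and Solomyak [BS] conjectured it for the values of polynomials with coefficients $0,1$, and proved bounds on the pair correlation averaged over the parameter.

Our method rests on one observation. Removing a prescribed set of quanta from all states that contain it translates their energies rigidly. If the set is random, this exhibits the spectrum at one energy as a positively associated thinning of the spectrum at a higher energy. Associated variables with small covariances are nearly independent, so two-point information controls everything. The argument was suggested by Mecke's characterization of Cox processes by thinning [Me], and it uses a form of Newman's inequality [N]. For geometric frequencies we add a transversality argument, as in [BS], and a metric theorem on integer polynomials. The latter is an analog, for growing degree, of a result of [BKM].

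We do not prove that the Klein–Gordon field has Poissonian pair correlation for any mass. For that system our results exclude level repulsion and reduce the Berry–Tabor conjecture to the two-point problem.

Section II fixes the notation and states a Weyl law, which is proved in Appendix A. Section III contains the deterministic results. Geometric frequencies are treated in Section IV, and the Diophantine estimate needed there is proved in Appendix B.

## II. Regular Kronecker systems

Here we describe the class of systems to be studied and define their local statistics.

**II.A.** Let $0<\omega_0\le\omega_1\le\cdots\to\infty$, and let $\nu(x)=\#\{k:\omega_k\le x\}$. The bosonic Fock space has a basis indexed by the set $X$ of finitely supported sequences $n=(n_k)$ of nonnegative integers. The generator of the flow is diagonal in this basis, with eigenvalues
$$H(n)=\sum_k n_k\omega_k .$$
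We list them with multiplicity as $E_1\le E_2\le\cdots$, and put $N(E)=\#\{j:E_j\le E\}$. The frequencies are assumed independent over $\mathbb Z$ in [KL], but we will not need this.

**Definition II.1.** The system is *regular* if there is a constant $C_0$ with $\nu(2x)\le C_0\nu(x)$ for all $x\ge\omega_0$.

*Example 1.* Every system with $\omega_k\sim Ak^\alpha$, $A,\alpha>0$, is regular. This covers Appendix B of [KL] and the Klein–Gordon frequencies $\sqrt{k^2+m^2}$, $k\ge1$.

*Example 2.* The system $\omega_k=\lambda^k$, $k\ge0$, is regular for every $\lambda>1$. Its frequencies are independent when $\lambda$ is transcendental.

**II.B.** Put $\phi(\beta)=-\sum_k\log(1-e^{-\beta\omega_k})$. Under the Gibbs measure $\mu_\beta(n)=e^{-\beta H(n)-\phi(\beta)}$ the $n_k$ are independent geometric variables. For $E>0$ let $\beta=\beta(E)$ solve $-\phi'(\beta)=E$, and set
$$\sigma^2=\phi''(\beta),\qquad K=\nu(1/\beta),\qquad \bar N(E)=\frac{e^{\beta E+\phi(\beta)}}{\sqrt{2\pi}\,\beta\sigma},\qquad \rho(E)=\bar N'(E).$$
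As $E\to\infty$ we have $\beta\to0$ and $K\to\infty$.

**Theorem II.2.** *For a regular system the following hold as $E\to\infty$.*

1. *$\beta E\asymp K$, and $\beta(E')=\beta(E)\big(1+O(|E'-E|/E)\big)$ for $E/2\le E'\le 2E$.*
2. *$N(E)\sim\bar N(E)$ and $\rho(E)\sim\beta N(E)$. Uniformly for $|u|\le K^{1/3}$,*
$$N(E+u/\beta)\sim e^uN(E).\tag{II.1}$$
3. *$\mu_\beta(|H-E|\ge v/\beta)\le2e^{-cv^2/K}$ for $0\le v\le K$. If $H(n)\le E$, then $\mu_\beta(n)\ge c/(\sqrt K\,N(E))$.*

*In Example 2 these statements are uniform for $\lambda$ in compact subsets of $(1,\infty)$.*

The formula for $N(E)$ is of the type found in [I] and [KL].

**II.C.** We modify $\bar N$ on a bounded set so that it is an increasing diffeomorphism of $[0,\infty)$. The *unfolded levels* are $\xi_j=\bar N(E_j)$, so that $\xi_j\sim j$. Their gaps are $g_j=\xi_{j+1}-\xi_j$. With $x$ uniformly distributed in $[0,M]$, let
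$$\Xi_M=\sum_j\delta_{\xi_j-x}.$$
Then $\mathbb E\,\Xi_M(A)\to|A|$ for every finite union $A$ of bounded intervals.

**Definition II.3.** The system has *Poissonian pair correlation* if, for every $s>0$,
$$\frac1M\,\#\{(i,j):\ i\ne j,\ \xi_i,\xi_j\le M,\ |\xi_i-\xi_j|\le s\}\longrightarrow2s .$$
It has *Poisson statistics* if $\Xi_M$ converges in distribution to the Poisson process of intensity one.

## III. Level repulsion and pair correlation

Throughout this section the system is regular and otherwise arbitrary. We write $Z^{(k)}=Z(Z-1)\cdots(Z-k+1)$, and we set $0^0=1$.

**III.A.** The next theorem compares the number of levels in a window with a Poisson variable, from both sides.

**Theorem III.1.** *Let $A$ be a finite union of bounded intervals, and let $Z_M=\Xi_M(A)$. As $M\to\infty$:*

1. *For every $k\ge1$, $\ \mathbb E Z_M^{(k)}\ge|A|^k-o(1)$.*
2. *For $0\le z\le1$,*
$$-o(1)\le\mathbb E z^{Z_M}-e^{-(1-z)|A|}\le\tfrac12(1-z)^2\big(\mathbb EZ_M^{(2)}-|A|^2\big)+o(1).$$

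Random variables are called *associated* if any two bounded nondecreasing functions of them have nonnegative covariance. By Harris' inequality, nonincreasing functions of independent variables are associated [EPW]. Let $\mathcal A_p$ be the set of laws of finite sums $\chi_1+\cdots+\chi_R$ of associated indicator variables with means at most $p$. The theorem follows from two lemmas.

**Lemma III.2.** *Suppose that $a=\mathbb EZ<\infty$, and that for every $p\in(0,1)$ the law of $Z$ is a mixture of laws in $\mathcal A_p$. Then $\mathbb EZ^{(k)}\ge a^k$ for all $k$, and for $0\le z<1$,*
$$0\le\mathbb Ez^Z-e^{-(1-z)a}\le\tfrac12(1-z)^2\big(\mathbb EZ^{(2)}-a^2\big).$$

*Proof.* Fix $p$, and let $\mathbb E'$ denote expectation in one component of the mixture. In that component put
$$p_i=\mathbb E'\chi_i,\qquad\alpha=\sum p_i,\qquad\Gamma=\sum_{i\ne j}\operatorname{Cov}(\chi_i,\chi_j)\ge0 .$$
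The average of $\alpha$ over the mixture is $a$. By association,
$$\mathbb E'Z^{(k)}\ge\sum_{i_1,\ldots,i_k\ \rm distinct}p_{i_1}\cdots p_{i_k}\ge(\alpha-kp)_+^k .$$
Jensen's inequality and the limit $p\to0$ give the first claim.

Let $w=1-z$ and $\Pi_j=\prod_{i<j}z^{\chi_i}$. Both $-\Pi_j$ and $\Pi_j+w\sum_{i<j}\chi_i$ are nondecreasing. Since $z^{\chi_j}=1-w\chi_j$, we get
$$0\le\operatorname{Cov}(z^{\chi_j},\Pi_j)\le w^2\sum_{i<j}\operatorname{Cov}(\chi_i,\chi_j).$$
By induction on $j$,
$$0\le\mathbb E'z^Z-\prod(1-wp_i)\le\tfrac12w^2\Gamma .$$
The product differs from $e^{-w\alpha}$ by at most $\sum p_i^2\le p\alpha$. By Taylor's formula,
$$0\le\mathbb Ee^{-w\alpha}-e^{-wa}\le\tfrac12w^2\operatorname{Var}\alpha .$$
Finally, $\mathbb E'Z^{(2)}=\alpha^2-\sum p_i^2+\Gamma$, so that
$$\operatorname{Var}\alpha+\mathbb E\Gamma\le\mathbb EZ^{(2)}-a^2+pa .$$
Combine these estimates and let $p\to0$. $\square$

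**Lemma III.3.** *Every subsequential limit law of $Z_M$ is, for every $p\in(0,1)$, a mixture of laws in $\mathcal A_p$.*

*Proof.* Let $E=\bar N^{-1}(M)$ and $\beta=\beta(E)$. Put $\Delta=2\log(1/p)$ and $E'=E+(2\Delta+1)/\beta$.

*Step 1: a random set of quanta.* Fix $\epsilon\in(0,1)$, and let $J=\nu(\epsilon/\beta)$, which tends to infinity. For $k<J$ put $m_k=\lceil\epsilon/(\beta\omega_k)\rceil$. Then $u_k=\beta m_k\omega_k$ lies in $[\epsilon,2\epsilon]$. Define a random element $b\in X$ with independent coordinates as follows. For $k<J$, let $b_k=m_k$ with probability $q=\Delta/(\epsilon J)$, and $b_k=0$ otherwise. For $k\ge J$, let $b_k=0$. With $h=\mathbb EH(b)$ we have
$$\beta h\le2\Delta,\qquad\operatorname{Var}(\beta H(b))\le4\epsilon\Delta.\tag{III.1}$$
For $n\in X$ let $D(n)=\#\{k<J:n_k<m_k\}$. Then $\mathbb P(b\le n)=(1-q)^{D(n)}$, where the order is coordinatewise.

Now choose $n$ uniformly in $\{H\le E'\}$. Subtracting $m_k$ quanta from mode $k$ and using (II.1), we find that $n_k\ge m_k$ has probability $e^{-u_k}+o(1)$. Likewise, two such events with $k\ne l$ occur together with probability $e^{-u_k-u_l}+o(1)$. The errors are uniform in $k$ and $l$. Hence $D(n)/J$ has mean at least $1-e^{-\epsilon}-o(1)$ and variance $o(1)$. It follows that $D(n)\ge\epsilon J/2$ with probability tending to one. Since $N(E')=O(M)$,
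$$\mathbb P(b\le n)\le e^{-\Delta/2}=p\quad\text{for all but $o(M)$ states with }H(n)\le E'.\tag{III.2}$$
This holds for each fixed $\epsilon$. We now let $\epsilon\to0$ so slowly with $M$ that it remains true. Then $\beta(H(b)-h)\to0$ in probability, by (III.1).

*Step 2: the coupling.* Let $y_0$ be independent of $b$, with $\bar N(y_0)$ uniform in $[0,M]$. Put
$$Z(y)=\#\{n:\bar N(H(n))-\bar N(y)\in A\},$$
so that $Z(y_0)$ has the law of $Z_M$. By Theorem II.2 and Scheffé's lemma, the density of $\beta(y_0-E)$ converges in $L^1$ to $e^u1_{u\le0}$. Translation is continuous in $L^1$. Therefore the law of
$$y=y_0+h-H(b)$$
differs from that of $y_0$ by $o(1)$ in total variation.

Let $Y=\#\{n:\rho(y_0)(H(n)-y)\in A\}$. With probability tending to one, every state counted by $Y$ or by $Z(y)$ satisfies
$$\bar N(H(n))-\bar N(y)=(1+o(1))\,\rho(y_0)(H(n)-y).$$
So $Y\ne Z(y)$ forces some $\xi_j-\bar N(y)$ to lie within $o(1)$ of the boundary of $A$. This has probability $o(1)$. Thus $Y$ and $Z_M$ have the same limit laws.

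*Step 3: association.* The set
$$\mathcal S=\{n:\rho(y_0)(H(n)-y_0-h)\in A\}$$
depends on $y_0$ but not on $b$. The map $n\mapsto n-b$ is a bijection from $\{n\in\mathcal S:n\ge b\}$ onto the states counted by $Y$. Hence
$$Y=\sum_{n\in\mathcal S}1_{b\le n}.\tag{III.3}$$
Given $y_0$, the summands are nonincreasing functions of the independent variables $b_k$, so they are associated.

Fix $U$ large, and consider the event $y_0\ge E-U/\beta$, whose probability tends to $1-e^{-U}$. On this event $\mathcal S\subset\{H\le E'\}$, and each state belongs to $\mathcal S$ with probability $O_U(1/M)$. Consequently $\#\mathcal S$ is tight. Also, with probability tending to one, $\mathcal S$ contains none of the exceptional states in (III.2).

For each $R$, the joint laws of $R$ associated indicators with means at most $p$ form a compact set. The conditional joint law of the summands in (III.3) is therefore a tight random element of the disjoint union of these sets, apart from an event of probability $o(1)$. Passing to a further subsequence gives the required mixture. $\square$

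*Proof of Theorem III.1.* It suffices to argue along a subsequence on which $Z_M$ converges in law to some $Z$ and the relevant factorial moment converges in $[0,\infty]$. By Fatou's lemma $\mathbb EZ\le|A|$, so the two lemmas give the left inequality in part 2. The remaining assertions are trivial for $k=1$, for $z=1$, and when the moment tends to infinity. Otherwise $Z_M$ is uniformly integrable, and $\mathbb EZ=|A|$. The assertions then follow from the lemmas and from $\mathbb EZ^{(k)}\le\lim\mathbb EZ_M^{(k)}$. $\square$

**III.B.** We draw two consequences. Both use the identity
$$\mathbb P\big(\Xi_M([0,s])=0\big)=\frac1M\sum_{\xi_j\le M}(g_j-s)_++o(1).\tag{III.4}$$

**Corollary III.4.** *For every regular system and every $s>0$,*
$$\liminf_{M\to\infty}\frac1M\#\{j:\xi_j\le M,\ g_j<s\}\ge\frac{s-1+e^{-s}}{s}.$$

*Proof.* By Theorem III.1 with $z=0$, the quantity (III.4) is at least $e^{-s}-o(1)$. Now sum the inequality $s\,1_{g_j<s}\ge s-g_j+(g_j-s)_+$, using $\sum_{\xi_j\le M}g_j\sim M$. $\square$

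The lower bound is $s/2+O(s^2)$. In the Wigner–Dyson ensembles the proportion of gaps below $s$ is $O(s^2)$, so those laws can never occur.

**Theorem III.5.** *A regular system with Poissonian pair correlation has Poisson statistics, and for every $s>0$,*
$$\frac1M\#\{j:\xi_j\le M,\ g_j>s\}\longrightarrow e^{-s}.$$

*Proof.* Let $A$ be a finite union of bounded intervals. The function $F(u)=|A\cap(A+u)|$ is even, continuous and compactly supported, and its integral is $|A|^2$. Hence, with $C$ depending on $A$,
$$\mathbb E\,\Xi_M(A)^{(2)}\le\frac1M\sum_{i\ne j,\ \xi_i,\xi_j\le M+C}F(\xi_i-\xi_j)\longrightarrow|A|^2 .$$
By Theorem III.1, $\mathbb P(\Xi_M(A)=0)\to e^{-|A|}$.

Kallenberg's criterion [K] states that point processes on $\mathbb R$ converge in distribution to a simple point process without fixed atoms if their void probabilities and mean values converge to those of the limit on all such sets $A$. This gives the first claim. The sums in (III.4) are convex functions of $s$ converging to $e^{-s}$. Their derivatives therefore converge, which is the second claim. $\square$

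**Remark.** Some restriction on the frequencies is necessary. The levels are equally spaced after unfolding both for a single frequency and for the frequencies $\log p$, $p$ prime.

## IV. Geometric frequencies

In this section $\omega_k=\lambda^k$, $k\ge0$. We identify $n\in X$ with the polynomial $\sum n_kx^k$, so that $H(n)=n(\lambda)$. From $\beta E=\log(1/\beta)/\log\lambda+O(1)$ we obtain
$$\beta\sim\frac{\log E}{E\log\lambda},\qquad K\asymp\log E.\tag{IV.1}$$

**IV.A.** Our goal is the following theorem.

**Theorem IV.1.** *For Lebesgue almost every $\lambda>1$, the system $\omega_k=\lambda^k$ has Poissonian pair correlation and Poisson statistics. For every $s>0$,*
$$\lim_{J\to\infty}\frac1J\,\#\Big\{2\le j\le J:\ \frac{j\log E_j}{\log\lambda}\cdot\frac{E_{j+1}-E_j}{E_j}>s\Big\}=e^{-s}.$$

Since $E_{j+1}-E_j\le1$, the quantity compared with $s$ equals $(1+o(1))g_j$. By Theorem III.5, only the pair correlation has to be established.

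We may restrict $\lambda$ to an interval $\Lambda=[\lambda_-,\lambda_+]\subset(1,\infty)$ with $\log\lambda_+\le1.001\log\lambda_-$. All constants may depend on $\Lambda$. Define
$$\mathcal F_t=\Big\{\sum c_kx^k\in\mathbb Z[x]:\ |c_k|\le e^t\lambda_-^{-k}\Big\},\qquad S_t=\frac{t^2}{2\log\lambda_-}.$$
The elements of $\mathcal F_t$ have degree at most $t/\log\lambda_-$, and $\log\#\mathcal F_t=S_t+O(t)$. The subset $\mathcal F_t^+$ of polynomials with nonnegative coefficients has at least $e^{S_t}$ elements. Call $\lambda\in\Lambda$ *$t$-exceptional* if some nonzero $P\in\mathcal F_t$ satisfies
$$|P(\lambda)|\le e^{-0.7S_t},\qquad|P'(\lambda)|\le e^{-0.35S_t}.\tag{IV.2}$$

**Proposition IV.2.** *For every $B$, the set of $t$-exceptional points has measure $O_B(t^{-B})$.*

This is proved in Appendix B.

**IV.B.** Let $t$ be a large integer, and put $S=S_t$ and $\delta=\exp(-t^{1/10})$. Let $G_t$ be the set of $\lambda\in\Lambda$ which are not $t'$-exceptional for any integer $t'\ge t^{1/30}$. Then $|\Lambda\setminus G_t|=O_B(t^{-B})$ for every $B$.

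A *frame* is a pair $(\lambda_0,E)$ with $\lambda_0\in\Lambda\cap t^{-3}\mathbb Z$ and $E\in[e^t,e^{t+2}]\cap t^{-1}e^t\mathbb Z$. There are $O(t^4)$ frames. Given one, let $N_0$ be the counting function for the parameter $\lambda_0$, let $\beta$ be the corresponding $\beta(E)$, and put
$$X_0=\{n:n(\lambda_0)\le E\},\qquad N=\#X_0,\qquad L=E\delta^4,\qquad I=\{\lambda\in\Lambda:|\lambda-\lambda_0|\le t^{-3}\}.$$
Let $I^+$ be the $2\delta^2$-neighborhood of $I$.

We have $1/\beta\asymp E/t$. Also $N\ge e^{0.99S}$, since $X_0$ contains every $n$ with $n_k\le E\lambda_0^{-k}/(Ct)$ for all $k$, where $C$ is a suitable constant. For $\lambda\in I^+$ and $n\in X$ of degree $O(t)$,
$$n(\lambda)=n(\lambda_0)\big(1+O(t^{-2})\big).\tag{IV.3}$$
At energies $O(E)$ this is a change of size $o(1/\beta)$. A difference $P$ of two elements of $X_0$ lies in $\mathcal F_{t+2}$ and satisfies $|P''|=O(t^2E)$ on $I^+$.

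For $\mathcal P\subset X_0\times X_0$ and a compactly supported continuous function $\varphi$, put
$$Q_\varphi(\mathcal P;\lambda,s)=\frac1s\sum_{(n,n')\in\mathcal P}\varphi\Big(\frac{n'(\lambda)-n(\lambda)}{s}\Big).$$
We omit $\mathcal P$ when it consists of all pairs. The first lemma evaluates this sum on the coarse scale $L$.

**Lemma IV.3.** *For a fixed nonzero $\varphi\ge0$, uniformly in the frame and in $\lambda\in I^+$,*
$$Q_\varphi(\lambda,L)\sim\tfrac12\beta N^2\int\varphi .$$

*Proof.* Let $N_\lambda$ be the counting function at $\lambda$. By (IV.3) and (II.1), $N_\lambda(E+u/\beta)\sim e^uN$ for bounded $u$. The difference $N_\lambda(y)-N_\lambda(y-1)$ counts the states with $n_0=0$ and energy at most $y$, so it is nondecreasing in $y$. Comparing it with its averages over intervals of length $\epsilon/\beta$, we see that it is asymptotic to $\beta e^uN$ at $y=E+u/\beta$, locally uniformly in $u$.

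Now $L\to\infty$ and $\beta L\to0$. Hence a state $n$ with $n(\lambda)=E+u/\beta$, $u<0$, contributes $(1+o(1))\beta e^uN\int\varphi$ to the sum, locally uniformly in $u$. Every state contributes $O(\beta N)$. Integrating against $Ne^u\,du$ over $u<0$ proves the lemma. $\square$

The second lemma bounds the average of the sum on fine scales. From now on, $g(x)=(1-|x|)_+^2$.

**Lemma IV.4.** *Let $\mathcal P\subset X_0\times X_0$ contain no diagonal pair, and let $0<\ell\le e^{-0.9S}$. For large $t$,*
$$\int_{I\cap G_t}Q_g(\mathcal P;\lambda,\ell)\,d\lambda\le(1+\delta^{1/2})\int_{I^+}Q_g(\mathcal P;\lambda,L)\,d\lambda+\delta^{1/2}\frac{N^2}{E}.$$

*Proof.* For a pair in $\mathcal P$ write $P=n'-n\ne0$. Only points with $|P(\lambda)|\le\ell$ contribute on the left. We split them according to the size of $P'(\lambda)$.

*Case 1: $|P'(\lambda)|\ge E\delta$.* Within distance $2\delta^2$ of $\lambda$, the derivative equals $P'(\lambda)(1+O(t^2\delta))$. So the component of $\{|P|\le L\}$ containing $\lambda$ lies in $I^+$, and $P$ maps it monotonically onto $[-L,L]$. By a change of variables, the integrals of $\ell^{-1}g(P/\ell)$ and $L^{-1}g(P/L)$ over this component agree up to a factor $1+O(t^2\delta)$. Summing over components and pairs gives the first term on the right.

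*Case 2: $|P'(\lambda)|\le e^{-0.36S}$.* Then $\lambda$ is $(t+2)$-exceptional, so this does not occur on $G_t$.

*Case 3: $E\eta/2<|P'(\lambda)|\le E\eta$, where $\eta=2^{-j}\delta\ge e^{-0.37S}$ and $j\ge0$.* Divide $I$ into at most $1/\eta$ intervals $J$ of length at most $\eta$. In each $J$ that meets $G_t$, choose $\lambda_J\in J\cap G_t$. If $P$ contributes on $J$, then
$$|P(\lambda_J)|=O(t^2E\eta^2),\qquad|P'(\lambda_J)|=O(t^2E\eta).\tag{IV.4}$$
We claim that at most $3N^2\eta^{2.6}$ pairs satisfy (IV.4).

Let $t'$ be the least integer with $S_{t'}\ge2.6\log(1/\eta)$. Then
$$ct^{1/20}\le t'\le0.981t+1,\qquad\eta\le e^{-0.38S_{t'}}.$$
Put $q=\lfloor Ee^{-1.01t'}\rfloor$, which is a large integer. For $R\in\mathcal F^+_{t'}$ we have $R(\lambda_0)=O(t'e^{1.001t'})$, and so $qR(\lambda_0)\le1/\beta$.

Fix $n$, and let $\mathcal T$ be the set of $n'\in X_0$ for which $n'-n$ satisfies (IV.4). The sums $n'+qR$, with $n'\in\mathcal T$ and $R\in\mathcal F_{t'}^+$, are all distinct. Indeed, a coincidence would give a nonzero $R_1\in\mathcal F_{t'}$ such that $qR_1$ satisfies (IV.4). Since $t^2E/q=e^{o(S_{t'})}$, this would make $\lambda_J$ $t'$-exceptional. All the sums have energy at most $E+1/\beta$ at $\lambda_0$. By (II.1), $\#\mathcal T\cdot e^{S_{t'}}\le3N$, and the claim follows.

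Each $P$ is monotone on each of $O(t)$ intervals. Its contribution to the integral over $J$ in the present case is therefore $O(t/(E\eta))$. The total for a given $\eta$ is $O(t\eta^{0.6}N^2/E)$. The sum over $\eta$ is at most $\delta^{1/2}N^2/E$. $\square$

**IV.C.** *Proof of Theorem IV.1.* An average over $\lambda$ will control individual values of $\lambda$ because the quantity being averaged is nonnegative. This works for windows containing a power of $t$ levels. We then reach the mean spacing by lowering the energy.

*Step 1: positivity.* Put $\ell=t^{10}E/N$. We have
$$Q_\varphi(\lambda,s)=\frac1{2\pi}\int\Big|\sum_{n\in X_0}e^{i\zeta n(\lambda)}\Big|^2\hat\varphi(s\zeta)\,d\zeta$$
for $\varphi=g$ and for even $\varphi\in C_c^\infty$. The transform $\hat g(\zeta)=4(\zeta-\sin\zeta)/\zeta^3$ satisfies
$$\hat g(\zeta)\asymp(1+\zeta^2)^{-1},\qquad\hat g(0)-\hat g(\zeta)\asymp\min(1,\zeta^2).$$
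The ratio $L/\ell$ is large. Treating separately the ranges $L|\zeta|\le C$ and $L|\zeta|>C$, for a large constant $C$, we get
$$\hat g(\ell\zeta)-\hat g(L\zeta)\ge c\min\big(L^2\zeta^2,(1+\ell^2\zeta^2)^{-1}\big).$$
For even $\varphi\in C_c^\infty$ and $\ell\le s\le L$, the difference $|\hat\varphi(s\zeta)-\hat\varphi(L\zeta)|$ is at most a constant times the same minimum. Hence $W(\lambda)=Q_g(\lambda,\ell)-Q_g(\lambda,L)$ is nonnegative, and
$$|Q_\varphi(\lambda,s)-Q_\varphi(\lambda,L)|\le C_\varphi W(\lambda).\tag{IV.5}$$

The diagonal contributes $N/\ell=t^{-10}N^2/E$ to $Q_g(\lambda,\ell)$. Apply Lemma IV.4 to all the other pairs. By Lemma IV.3, $Q_g(\lambda,L)=O(tN^2/E)$ on $I^+$. Moreover, $I^+\setminus(I\cap G_t)$ has measure $O_B(t^{-B})$. Thus
$$\int_{I\cap G_t}W\,d\lambda=O(t^{-10}N^2/E).$$
Outside a subset of $I\cap G_t$ of measure $O(t^{-10})$ we therefore have
$$W(\lambda)\le N^2/E.\tag{IV.6}$$

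*Step 2: atypical pairs.* For $c\in\mathbb Z[x]$ write $c=c_+-c_-$, where $c_\pm\in X$ have disjoint supports, and put $r(c)=\max(c_+(\lambda_0),c_-(\lambda_0))$. The pairs with $n'-n=c$ are parametrized by the coordinatewise minimum $n\wedge n'$. The number of those with $n(\lambda_0),n'(\lambda_0)\le y$ is thus
$$N_0(y-r(c)).\tag{IV.7}$$

Let $\tilde E=-\phi'(2\beta)$, computed at $\lambda_0$, so that $\tilde E\asymp E$. Call $c$ *typical* if
$$|E-r(c)-\tilde E|\le3t^{2/3}/\beta .$$
Let $\mathcal P$ be the set of off-diagonal pairs in $X_0\times X_0$ whose difference is not typical. We have
$$r(n'-n)=\max\big(n(\lambda_0),n'(\lambda_0)\big)-(n\wedge n')(\lambda_0).$$
Under $\mu_\beta\otimes\mu_\beta$, the minimum $n\wedge n'$ has law $\mu_{2\beta}$. Part 3 of Theorem II.2, applied at $E$ and at $\tilde E$, gives
$$\#\mathcal P=O\big(te^{-ct^{1/3}}N^2\big).$$
Hence $Q_g(\mathcal P;\lambda,L)\le\#\mathcal P/L\le\delta N^2/E$. By Lemma IV.4 and Markov's inequality,
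$$Q_g(\mathcal P;\lambda,t^3\ell)\le\delta^{1/4}N^2/E\tag{IV.8}$$
outside a subset of $I\cap G_t$ of measure $O(\delta^{1/4})$.

There are $O(t^4)$ frames, so the Borel–Cantelli lemma applies. For almost every $\lambda\in\Lambda$ and all large $t$, the bounds (IV.6) and (IV.8) hold in every frame with $\lambda\in I$. We fix such a $\lambda$.

*Step 3: lowering the energy.* Let $\varphi\in C_c^\infty$ be even, nonnegative and nonzero. Let $E_*$ be large, and put $s=1/\rho_\lambda(E_*)$, where $\rho_\lambda$ is the level density at $\lambda$. With $t=\lfloor\log E_*\rfloor$, choose a frame such that $\lambda\in I$ and
$$\Delta=\beta(E-E_*)=13\log t+O(1).$$
By (II.1), (IV.1) and (IV.3),
$$N_\lambda(E_*)\sim e^{-\Delta}N,\qquad s\beta e^{-\Delta}N\to1,\qquad s\asymp t^2\ell .$$
Combine (IV.5), (IV.6) and Lemma IV.3. The diagonal is negligible because $s\beta N\to\infty$. Using (IV.7), we obtain
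$$\sum_{c\ne0}N_0(E-r(c))\,\varphi(c(\lambda)/s)\sim\tfrac12s\beta N^2\int\varphi.\tag{IV.9}$$

Now replace $E$ on the left by any $E''=E-(\Delta+o(1))/\beta$. If $c$ is typical and $y=E-r(c)$, then $y=\tilde E(1+O(t^{-1/3}))$. So the inverse temperature at $y$ is $2\beta(1+O(t^{-1/3}))$, and (II.1) gives
$$N_0(E''-r(c))\sim e^{-2\Delta}N_0(E-r(c))$$
uniformly in typical $c$. By (IV.8), the other $c$ contribute $O(t^3\ell\,\delta^{1/4}N^2/E)$ to (IV.9). They contribute no more after the replacement. This bound is $o(e^{-2\Delta}s\beta N^2)$, because $e^{2\Delta}\asymp t^{26}$. The replacement thus multiplies the sum in (IV.9) by $(1+o(1))e^{-2\Delta}$.

By (IV.3), the set $\{n(\lambda)\le E_*\}$ lies between two sets $\{n(\lambda_0)\le E''\}$ of this kind. We conclude that
$$\sum_{i\ne j,\ E_i,E_j\le E_*}\varphi\big(\rho_\lambda(E_*)(E_i-E_j)\big)\sim\tfrac12N_\lambda(E_*)\int\varphi.\tag{IV.10}$$

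*Step 4: unfolding.* Let $R(E,d)$ count the ordered pairs $i\ne j$ with $E_i,E_j\le E$ and $|E_i-E_j|\le d$. By (IV.10),
$$R\big(E,a/\rho_\lambda(E)\big)\sim aN_\lambda(E),$$
locally uniformly in $a>0$. Fix a small $\epsilon>0$, and let $\bar N(E)=M$ and $\bar N(E')=(1+\epsilon)M$. Then $\rho_\lambda(E')/\rho_\lambda(E)\to1+\epsilon$, so
$$R\big(E',a/\rho_\lambda(E)\big)-R\big(E,a/\rho_\lambda(E)\big)=(2\epsilon+\epsilon^2)aM+o(M).$$
Between $E$ and $E'$ the density is $\rho_\lambda(E)(1+O(\epsilon))$. Hence the pairs with $|\xi_i-\xi_j|\le a$ whose larger member lies in $(M,(1+\epsilon)M]$ number $2a\epsilon M(1+O(\epsilon))$ for large $M$. Sum over a geometric progression of values of $M$ and let $\epsilon\to0$. This proves that the pair correlation is Poissonian. $\square$

**Remark.** The theorem fails for some transcendental $\lambda$. If $\lambda=p/q$, all but $o(N(E))$ states below $E$ have $n_0\ge p$, and such a state is degenerate with $n+qx-p$. Asymptotically at least half of the gaps then vanish. By continuity and Baire's theorem, the exponential law fails on a dense $G_\delta$ set of parameters.

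## Appendix A. A Weyl law under a doubling condition

We prove Theorem II.2 by the local limit method of Stone [St]. All constants depend only on $C_0$.

Write $y_k=\beta\omega_k$. For $j=1,2,3$,
$$\beta^j|\phi^{(j)}(\beta)|=\sum_ky_k^j\sum_{m\ge1}m^{j-1}e^{-my_k}\asymp K.\tag{A.1}$$
Indeed, the $k$-th term is comparable to $1$ when $y_k\le1$ and is $O(e^{-y_k/2})$ otherwise, while $\nu(2^i/\beta)\le C_0^iK$.

Since $d\beta/dE=-1/\sigma^2$, it follows that $\log\beta$ and $\log\sigma$ have derivatives $O(\beta/K)=O(1/E)$. This proves part 1. Since $\beta E+\phi(\beta)$ has derivative $\beta$, it also shows that $(\log\bar N)'=\beta(1+O(1/K))$. Part 2 is thereby reduced to $N\sim\bar N$.

Let $Y=\beta(H-E)$ under $\mu_\beta$. Then
$$N(E)=e^{\beta E+\phi(\beta)}\,\mathbb E\big[e^Y1_{Y\le0}\big].\tag{A.2}$$
Put $\Phi(\tau)=\mathbb Ee^{i\tau Y}$. We have $|\phi'''(\beta(1-i\tau))|\le|\phi'''(\beta)|$, so
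$$\log\Phi(\tau)=-\tfrac12\tau^2\beta^2\sigma^2+O(K|\tau|^3).$$
Moreover,
$$|\Phi(\tau)|^{-2}=\prod_k\Big(1+\frac{\sin^2(\tau y_k/2)}{\sinh^2(y_k/2)}\Big).$$
Fix $T\ge1$. If $|\tau|\le T$ and $y_k\le1/T$, the $k$-th factor is at least $1+\tau^2/2$. By regularity there are at least $c_TK$ such $k$ when $E$ is large. Hence $|\Phi(\tau)|\le\exp(-c'_TK\tau^2)$ for $|\tau|\le T$.

Let $f$ be continuous and integrable, with compactly supported Fourier transform. Fourier inversion and dominated convergence give
$$\sqrt{2\pi}\,\beta\sigma\,\mathbb Ef(Y)\longrightarrow\int f .$$
The function $e^y1_{y\le0}$ has majorants and minorants of this kind whose integrals are arbitrarily close to $1$ [GV]. Now (A.2) yields $N\sim\bar N$.

For $|u|\le1/2$, (A.1) gives $\log\mathbb Ee^{uY}=O(Ku^2)$. Chernoff's bound then gives the first assertion of part 3. The second follows from $\mu_\beta(n)\ge e^{-\beta E-\phi(\beta)}$ and the formula for $N(E)$. In Example 2, $C_0$ is bounded and $K\to\infty$ uniformly on compact sets of $\lambda$, so all the estimates are uniform there. $\square$

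## Appendix B. Integer polynomials with small value and small derivative

This appendix proves Proposition IV.2. If many points were exceptional, integer combinations of the corresponding polynomials would produce more pairs $(P(\lambda_0),P'(\lambda_0))$ than there are polynomials available. The construction is a version of the method of diminishing ranges.

We first bound clusters of roots, using discriminants as in Mahler's work [Mah].

**Lemma B.1.** *For $\lambda$ outside a set of measure $e^{-\sqrt t}$, and for all $l\ge2\sqrt t$, every nonzero $P\in\mathcal F_t$ has at most $Ct/\sqrt l$ roots, counted with multiplicity, in the disc $|z-\lambda|\le e^{-l}$.*

*Proof.* For a nonzero $Q\in\mathbb Z[x]$ put $s(Q)=\deg Q+\log M(Q)$, where $M$ is the Mahler measure. This quantity is nonnegative and additive under products, and $s(P)=O(t)$ on $\mathcal F_t$. So it suffices to show that an irreducible nonconstant $Q$ has at most $8s(Q)/\sqrt l$ roots in the disc.

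The coefficients of $Q$ are bounded by $e^{s(Q)}$. For an integer $j\ge1$, there are therefore at most $e^{5j^2}$ polynomials with $s\le j$. For every $j$, remove the real points within $e^{-\sqrt t-7j^2}$ of a root of one of them. The removed set has measure at most $e^{-\sqrt t}$.

Let $Q$ have degree $d$, let $s=s(Q)$, and suppose that $r\ge1$ of its roots lie in the disc. Then $l\le\sqrt t+7\lceil s\rceil^2$, so $l\le56s^2$. This settles the case $r=1$. For $r\ge2$, we use that the discriminant is a nonzero integer:
$$1\le|\operatorname{disc}Q|\le2^{d(d-1)}M(Q)^{2d-2}e^{-lr(r-1)}.$$
This gives $lr(r-1)\le s^2$, and hence $r\le2s/\sqrt l$. $\square$

*Proof of Proposition IV.2.* Write $S=S_t$. Let $\mathcal E$ be the set of $t$-exceptional points outside the set removed in Lemma B.1. We assume that $|\mathcal E|\ge t^{-B}$ and derive a contradiction for large $t$. Exponents written $O(1)$ may depend on $B$.

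*Step 1: growth profiles.* For $\lambda\in\mathcal E$, let $P_\lambda$ be the first nonzero polynomial satisfying (IV.2), in a fixed ordering of $\mathcal F_t$. Let $a$ be its leading coefficient. For each of its roots $\alpha$ put $d_\alpha=-\log|\alpha-\lambda|$, and define
$$\psi_\lambda(l)=-\log|a|+\sum_\alpha\min(d_\alpha,l).$$
By Jensen's formula, $-\psi_\lambda(l)$ is the mean of $\log|P_\lambda|$ on the circle of radius $e^{-l}$ about $\lambda$. The function $\psi_\lambda$ is nondecreasing, and its slope at $l$ is the number of roots inside that circle.

On bounded sets, $P_\lambda$ and $P_\lambda''$ are at most $e^{O(t)}$. So $-O(t)\le\psi_\lambda(0)\le0$, and (IV.2) with Taylor's formula gives
$$\psi_\lambda(0.35S)\ge0.7S-O(t).\tag{B.1}$$
By Lemma B.1, $\psi_\lambda(l)\le O(t^{3/2})+2Ct\sqrt l$. We can therefore fix a small constant $\theta\in(0,0.1)$ such that, with $l_0=\theta S$,
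$$\psi_\lambda(l_0)\le0.01S.\tag{B.2}$$
Again by Lemma B.1, the number of roots with $d_\alpha\ge l_0/2$ is bounded by a constant $r_0$.

Classify the points of $\mathcal E$ by the integer part of $\psi_\lambda(l_0/2)$ and by the list of integer parts of $\min(d_\alpha,S)$ over these roots. There are $t^{O(1)}$ classes, so some class $\mathcal E'$ has measure at least $t^{-O(1)}$. Any two profiles in $\mathcal E'$ differ by $O(1)$ on $[l_0/2,S]$.

Put $\eta=|\mathcal E'|/(2|\Lambda|+5)$. There is a point $\lambda_0\in\mathcal E'$ such that
$$|\mathcal E'\cap(\lambda_0-\ell,\lambda_0+\ell)|\ge\eta\ell\qquad\text{for all }0<\ell\le1.\tag{B.3}$$
Otherwise we could cover a compact subset of $\mathcal E'$, carrying half of its measure, by finitely many intervals violating (B.3), with each point covered at most twice. That would give $|\mathcal E'|/2\le\eta(|\Lambda|+2)$, which is false.

Let $\psi=\psi_{\lambda_0}$. Let $l_1$ be the smaller of $0.35S$ and the largest $d_\alpha$ for $\lambda_0$. Then $\psi(l_1)=\psi(0.35S)$, and $l_1>l_0$ by (B.1) and (B.2). On $\mathbb R^2$ introduce the norms
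$$\|(y,y')\|_l=e^{\psi(l)}\max\big(|y|,e^{-l}|y'|\big).$$
For a polynomial $P$ write $v(P)=(P(\lambda_0),P'(\lambda_0))$.

*Step 2: a basis at every scale.* We claim that there is $T=t^{O(1)}$ with the following property. For each $l\in[l_0,l_1]$ there are $P_1,P_2\in\mathcal F_t$ with $\|v(P_i)\|_l\le T$, such that every $v\in\mathbb R^2$ can be written as
$$v=x_1v(P_1)+x_2v(P_2),\qquad|x_i|\le T\|v\|_l .$$

Put $w=3\log(t/\eta)=O(\log t)$. The common list of the class has at most $r_0$ entries. So there is $l'\le l-w-1$, with $l-l'=O(\log t)$, such that no $d_\alpha$ of any point of $\mathcal E'$ lies within $w$ of $l'$. The number $r$ of roots with $d_\alpha>l'$ is the same throughout $\mathcal E'$. It satisfies $1\le r\le r_0$, the lower bound because $l\le l_1$.

Put $\ell=e^{-l'}$. By (B.3), we can choose $\lambda_1,\lambda_2\in\mathcal E'$ within $\ell$ of $\lambda_0$ such that the three points are at mutual distances at least $\eta\ell/8$. Let $P_i=P_{\lambda_i}$. Exactly $r$ roots of $P_i$ lie within $\ell e^{-w}$ of $\lambda_i$. The other $O(t)$ roots are at distance at least $\ell e^w$ from it. Factoring $P_i$, we obtain
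$$t^{-O(1)}\le e^{\psi(l')}|P_i(\lambda_0)|\le t^{O(1)},\qquad\frac{\ell P_i'(\lambda_0)}{P_i(\lambda_0)}=\frac{r\ell}{\lambda_0-\lambda_i}+O(\eta t^{-2}).$$
The two main terms on the right are $O(1/\eta)$ and differ by at least $\eta/8$. Hence the matrix with columns $e^{\psi(l')}\big(P_i(\lambda_0),\ell P_i'(\lambda_0)\big)$ and its inverse have entries bounded by $t^{O(1)}$. The norms at $l$ and at $l'$ agree up to a factor $t^{O(1)}$, so the claim follows.

*Step 3: counting.* Start with any $v$ such that $\|v\|_{l_0}\le1$. Let $l$ run from $l_0$ to $l_1$ in $O(t^2)$ steps of length at most one. At each step, expand the current vector in the basis of Step 2, round the coefficients to the nearest integers, and subtract the resulting combination. The remainder has norm at most $T$ at the current scale, and at most $e^{r_0}T$ at the next. All the integer coefficients are therefore $O(T^2)$.

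The sum of the subtracted polynomials is an element $P\in\mathcal F_{t+O(\log t)}$ with $\|v-v(P)\|_{l_1}\le T$. So the unit ball of $\|\cdot\|_{l_0}$ is covered by $\#\mathcal F_{t+O(\log t)}$ balls of radius $T$ for $\|\cdot\|_{l_1}$. The unit ball of $\|\cdot\|_l$ has area $4e^{l-2\psi(l)}$. Comparing areas, and using (B.1), (B.2) and $l_1\le0.35S$, we find
$$S+O(t\log t)\ge2\psi(l_1)-l_1-2\psi(l_0)+l_0\ge1.03S-O(t).$$
Since $S\asymp t^2$, this is impossible for large $t$. $\square$

## References

[B] Bleher, P.: The energy level spacing for two harmonic oscillators with generic ratio of frequencies, *J. Stat. Phys.* **63**, 261–283 (1991)

[BCMN] Borgs, C., Chayes, J., Mertens, S., Nair, C.: Proof of the local REM conjecture for number partitioning I, *Random Struct. Algorithms* **34**, 217–240 (2009)

[BKM] Bernik, V., Kleinbock, D., Margulis, G.: Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions, *Int. Math. Res. Notices*, 453–486 (2001)

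[BS] Benjamini, I., Solomyak, B.: Spacings and pair correlations for finite Bernoulli convolutions, arXiv:0808.1568

[BT] Berry, M.V., Tabor, M.: Level clustering in the regular spectrum, *Proc. Roy. Soc. London A* **356**, 375–394 (1977)

[CMM] Cunden, F.D., Maltsev, A., Mezzadri, F.: Density and spacings for the energy levels of quadratic Fermi operators, arXiv:1609.09777

[DH] De Roeck, W., Hannani, A.: Many-body localization and Poisson statistics in the Quantum Sun model, arXiv:2506.13511

[EM] Elkies, N., McMullen, C.: Gaps in $\sqrt n$ mod 1 and ergodic theory, *Duke Math. J.* **123**, 95–139 (2004)

[EMM] Eskin, A., Margulis, G., Mozes, S.: Quadratic forms of signature (2,2) and eigenvalue spacings on rectangular 2-tori, *Ann. Math.* **161**, 679–725 (2005)

[EMV] El-Baz, D., Marklof, J., Vinogradov, I.: The two-point correlation function of the fractional parts of $\sqrt n$ is Poisson, *Proc. Amer. Math. Soc.* **143**, 2815–2828 (2015)

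[EPW] Esary, J., Proschan, F., Walkup, D.: Association of random variables, with applications, *Ann. Math. Statist.* **38**, 1466–1474 (1967)

[GV] Graham, S.W., Vaaler, J.D.: A class of extremal functions for the Fourier transform, *Trans. Amer. Math. Soc.* **265**, 283–302 (1981)

[I] Ingham, A.: A Tauberian theorem for partitions, *Ann. Math.* **42**, 1075–1090 (1941)

[K] Kallenberg, O.: Characterization and convergence of random measures and point processes, *Z. Wahrsch. Verw. Gebiete* **27**, 9–21 (1973)

[KL] Klimek, S., Leśniewski, A.: Quantized Kronecker flows and almost periodic quantum field theory, *J. Math. Phys.* **38**, 5605–5625 (1997)

[KMW] Kim, W., Marklof, J., Welsh, M.: Values of ternary quadratic forms at integers and the Berry–Tabor conjecture for 3-tori, arXiv:2601.03209

[L] Lutsko, C.: Poissonian pair correlation for the three-particle Sutherland model, arXiv:2609.03112

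[Mah] Mahler, K.: Über das Maß der Menge aller $S$-Zahlen, *Math. Ann.* **106**, 131–139 (1932)

[Maj] Major, P.: Poisson law for the number of lattice points in a random strip with finite area, *Probab. Theory Related Fields* **92**, 423–464 (1992)

[Mar] Marklof, J.: The $n$-point correlations between values of a linear form, *Ergod. Th. Dynam. Sys.* **20**, 1127–1172 (2000)

[Me] Mecke, J.: Eine charakteristische Eigenschaft der doppelt stochastischen Poissonschen Prozesse, *Z. Wahrsch. Verw. Gebiete* **11**, 74–81 (1968)

[N] Newman, C.M.: Normal fluctuations and the FKG inequalities, *Comm. Math. Phys.* **74**, 119–128 (1980)

[Sa] Sarnak, P.: Values at integers of binary quadratic forms, *CMS Conf. Proc.* **21**, 181–203 (1997)

[Si] Sinai, Ya.G.: Poisson distribution in a geometric problem, *Adv. Soviet Math.* **3**, 199–214 (1991)

[St] Stone, C.: A local limit theorem for nonlattice multi-dimensional distribution functions, *Ann. Math. Statist.* **36**, 546–551 (1965)

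[V] VanderKam, J.: Correlations of eigenvalues on multi-dimensional flat tori, *Comm. Math. Phys.* **210**, 203–223 (2000)
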